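\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hull}{\operatorname{hull}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{K\"ahler compactifications of Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold and $D$ a simple normal crossing divisor with Stein complement.
We prove that $X$ is projective whenever $K_X+D$ is pseudo-effective.
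In general, we show that only complex tori can obstruct projectivity: if $Z$ is the base of the MRC fibration of $X$, then a very general fiber of the algebraic reduction of $Z$ is bimeromorphic to a finite quotient of a torus.
This determines exactly which bases of algebraic dimension zero occur.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The bimeromorphic classification of compact K\"ahler manifolds has advanced quickly.
Uniruledness is now known to be detected by the canonical class~\cite{Ou25}, the maximally rationally connected (MRC) fibration has a projective model~\cite{CH24}, and good minimal models have been constructed in all dimensions~\cite{HX26,HW26,HL26}.

A \emph{K\"ahler compactification} of a complex manifold $U$ is a pair $(X,D)$, where $X$ is a compact K\"ahler manifold and $D$ is a reduced simple normal crossing divisor with $X\setminus D\simeq U$.
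If $U$ is Stein, it has many holomorphic functions, but all the non-constant ones may have essential singularities along $D$.
This happens in Serre's example, where $U\simeq(\cc^*)^2$ and $X$ is ruled over an elliptic curve~\cite[Chapter VI]{Har70}.
The same construction works over every complex torus (see~\cite{GW20}), so $X$ need not be projective.

This raises the question of when a K\"ahler compactification of a Stein manifold is projective, and whether anything other than tori can prevent it.
For surfaces, projectivity always holds, by work of Howard and Vo Van Tan~\cite{How68,VVT89}.
In higher dimensions, H\"oring and Peternell pose the problem of finding the conditions imposed by a Stein complement~\cite[Problem 1.5]{HP21}.
For smooth $D$, they prove that the normal bundle is pseudo-effective.
Pereira shows that it is not numerically trivial if $\dim X\geq 3$~\cite{Per22}.
These results concern the boundary, and we know of no earlier result in arbitrary dimension on the algebraic dimension $a(X)$.
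Our first theorem answers the question above. Recall that $X$ is projective if and only if the base of its MRC fibration is projective.

\begin{theorem}\label{thm:main}
Let $(X,D)$ be a K\"ahler compactification of a Stein manifold, and let $Z$ be the base of the MRC fibration of $X$.
\begin{enumerate}
\item If $K_X+D$ is pseudo-effective, for instance if $X$ is not uniruled, then $X$ is projective.
\item In all cases, a very general fiber of the algebraic reduction of $Z$ is bimeromorphic to the quotient of a complex torus by a finite group.
\end{enumerate}
\end{theorem}

\begin{remark}
When $a(Z)=0$, statement (2) has a converse. A non-uniruled compact K\"ahler manifold of algebraic dimension zero is the MRC base of a K\"ahler compactification of a Stein manifold \emph{if and only if} it is bimeromorphic to a finite quotient of a torus.
We do not claim a converse when $0<a(Z)<\dim Z$.
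\end{remark}

Example~\ref{ex:tori} proves this converse. Example~\ref{ex:three} shows that non-projective compactifications appear already in dimension three.

Statement (1) follows from a bound on the number of independent holomorphic functions on $X\setminus D$, with no restriction on their growth.

\begin{theorem}\label{thm:rank}
Let $X$ be a compact K\"ahler manifold and $D$ a reduced simple normal crossing divisor with $K_X+D$ pseudo-effective.
Then every holomorphic map $X\setminus D\to\cc^N$ has rank at most $a(X)$.
\end{theorem}

To prove it, we use~\cite{CH24} and~\cite{Ou25} to fiber $X$ in projective varieties over a base with pseudo-effective canonical class.
This reduction is used in~\cite{HMY25} for a projectivity criterion when $-(K_X+D)$ is nef.
A logarithmic version of an argument of Fujiki~\cite{Fuj83} shows that our fibers are toric, and we then expand functions in Laurent series along them.

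The main difficulty in Theorem~\ref{thm:main}.(2) is to exclude symplectic varieties, the other building blocks of manifolds of algebraic dimension zero (see~\cite{Fuj83,Cam26}).
Here the structure group of $X\dashrightarrow Z$ may be non-reductive, so no series expansion is available.
We prove a Liouville theorem instead.

\begin{theorem}\label{thm:liouville}
Let $Z$ be an irreducible symplectic variety containing no divisor, and let $\mathcal E$ be a coherent sheaf of rank $r$ on $Z$.
After a finite cover of $Z$, and over a dense Zariski open set, the frame bundle of $\mathcal E$ has a reduction $P$ to a connected algebraic subgroup of $GL_r$ such that every plurisubharmonic function on $P$ is constant.
\end{theorem}

The proofs rely on two abundance theorems from 2026 which are at present available as preprints. They are stated below as Theorem~\ref{thm:gmm} and Theorem~\ref{thm:syz}.(1).

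\section{Preliminaries}

Varieties are reduced and irreducible complex spaces, and manifolds are connected.
Finite covers are normal, and Zariski open sets are non-empty.
A plurisubharmonic (psh) function is not identically $-\infty$.

\subsection{Minimal models}
This subsection collects what we need from the minimal model program.
A compact K\"ahler manifold is non-uniruled if and only if its canonical class is pseudo-effective~\cite{Ou25}.
A normal variety is \emph{strongly $\qq$-factorial} if each reflexive sheaf of rank one has an invertible reflexive power.
The next result rests on OpenAI's K\"ahler abundance theorem.

\begin{theorem}[{\cite[Theorem 1.1, Corollary 1.2]{HW26}; see also~\cite{HL26}}]\label{thm:gmm}
Let $(F,\Delta)$ be a klt pair with rational coefficients on a compact K\"ahler manifold, with $K_F+\Delta$ pseudo-effective.
Then it has a good minimal model.
In particular, there is a bimeromorphic contraction $F\dashrightarrow F'$ to a strongly $\qq$-factorial compact K\"ahler klt pair $(F',\Delta')$ such that $K_{F'}+\Delta'$ is semiample and has the same Iitaka dimension as $K_F+\Delta$.
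\end{theorem}

\begin{lemma}\label{lem:contract}
Let $F$ be a non-uniruled compact K\"ahler manifold and $E$ a reduced divisor with $\kappa(K_F+E)\leq 0$.
Then there is a bimeromorphic contraction $F\dashrightarrow F'$ which contracts $E$, where $F'$ is compact K\"ahler, klt and strongly $\qq$-factorial, and $K_{F'}\sim_\qq 0$.
\end{lemma}

\begin{proof}
Take a good minimal model of $(F,\epsilon E)$ for a small rational $\epsilon>0$.
Then $K_{F'}+\epsilon E'\sim_\qq0$.
By Theorem~\ref{thm:gmm} we also have $\kappa(F)\geq0$, so $K_{F'}$ is $\qq$-effective. Hence $E'=0$.
\end{proof}

\subsection{MRC fibration and algebraic reduction}
We now record the properties of the two fibrations in Theorem~\ref{thm:main}.
The base of the MRC fibration is not uniruled.
A fibration of compact K\"ahler manifolds with rationally connected general fiber is bimeromorphic to a projective morphism~\cite{CH24}.

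In the next two lemmas, $Z$ is a compact K\"ahler manifold, $f\colon Z\to A$ is a holomorphic algebraic reduction with $A$ projective, and $F$ is a very general fiber.

\begin{lemma}[cf.~{\cite[Theorem 12.1]{Uen75}}]\label{lem:ueno}
Let $L$ be a line bundle on $Z$. Then $\kappa(L|_F)\leq0$.
If $H^0(F,L|_F)\neq0$, then $L$ has a non-zero meromorphic section.
\end{lemma}

\begin{proof}
Fix $k\geq 1$. For $H$ sufficiently ample on $A$, the sections of $L^k\otimes f^*H$ restrict onto $H^0(F,L^k|_F)$.
The ratio of two of them is constant on $F$.
\end{proof}

\begin{lemma}\label{lem:linear}
No connected component of the space of effective divisors on $F$ is a linear system of positive dimension.
\end{lemma}

\begin{proof}
The relative cycle space of $f$ has countably many irreducible components, each compact and bimeromorphic to a K\"ahler manifold~\cite{Fuj82}.
Suppose that $|\Delta|$ is a linear system as in the statement.
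Since $F$ is very general, $|\Delta|$ is a connected component of a general fiber of some component $\mathcal D\to A$ which dominates $A$.
So the Stein factorization of a K\"ahler resolution of $\mathcal D\to A$ has a smooth rational fiber.
Its general fiber is then rationally connected, and $\mathcal D$ is Moishezon.
Send $z\in Z$ to the cycle of members of $\mathcal D$ containing $z$.
This is a meromorphic map from $Z$ to a Chow variety of a projective model of $\mathcal D$.
It is not constant on $F$, a contradiction.
\end{proof}

\subsection{Symplectic varieties}
Finally, we prove two lemmas on symplectic varieties without meromorphic functions.
A normal compact K\"ahler variety is \emph{symplectic} if its smooth locus carries a symplectic form $\sigma$ which extends to a resolution.
It is \emph{primitive} if $h^1(\oo)=0$ and $\sigma$ spans the reflexive $2$-forms.
It is \emph{irreducible} if $\sigma$ generates the algebra of reflexive forms on every quasi-\'etale cover.

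\begin{theorem}[{\cite[Theorem A]{BGL22}}]\label{thm:bb}
A compact K\"ahler klt variety with numerically trivial canonical class has a quasi-\'etale cover $T\times Y$, where $T$ is a torus and $Y$ is a product of irreducible symplectic varieties and irreducible Calabi--Yau varieties of dimension at least three.
\end{theorem}

The Calabi--Yau factors are projective, since they have no reflexive $2$-forms.
No quasi-\'etale cover of a factor of $Y$ has a non-zero vector field.

Let $H$ be primitive symplectic of dimension $2m$, with Beauville--Bogomolov--Fujiki form $q$.
We use the following facts from~\cite[\S\S 4--6]{BL22}.
The form $q$ has signature $(3,b_2-3)$. On $(1,1)$-classes, $q(\beta)$ is a positive multiple of $\int\beta^2(\sigma\bar\sigma)^{m-1}$.
A line bundle whose class lies in the positive cone is big, and then $H$ is projective.
Locally trivial deformations satisfy the local Torelli theorem and admit simultaneous resolutions.

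\begin{theorem}\label{thm:syz}
Let $L$ be a line bundle on a primitive symplectic variety $H$.
\begin{enumerate}
\item If $H$ is projective and $L$ is nef, then $L$ is semiample.
\item If $L^k$ is the pull-back of a very ample line bundle under a Lagrangian fibration, then the same holds on all small locally trivial deformations of $(H,L)$, after replacing $k$ by a fixed multiple.
\end{enumerate}
\end{theorem}

Part (1) is a case of the generalized abundance theorem for projective klt pairs~\cite{OAI26}, because $h^1(\oo_H)=0$.
Part (2) is contained in~\cite[Theorem B]{OR25}, which extends a theorem of Matsushita.
For smooth $H$, the next lemma is a consequence of the hyperk\"ahler SYZ theorem (see~\cite{EM26}).

\begin{lemma}\label{lem:negdef}
If $H$ is primitive symplectic and $a(H)=0$, then $q$ is negative definite on $NS(H)_\rr$.
\end{lemma}

\begin{proof}
As $H$ is not projective, $q$ is negative semi-definite on $NS(H)_\rr$.
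If it is not definite, there is a line bundle $L$ whose class $\ell\neq0$ is isotropic and lies in the closure of the positive cone.
Let $(H_t,L_t)$ be the universal locally trivial deformation of $(H,L)$.
Its base is a small connected neighborhood of $[\sigma]$ in the period domain of the lattice $\ell^\perp$.

Take a simultaneous resolution with a continuous family of K\"ahler forms.
If $\Delta$ is an effective $\qq$-Cartier divisor on $H_t$ whose class is within distance one of $\ell$, then its pull-back has bounded volume, and hence bounded multiplicities.
Since $H_t$ has canonical singularities, $(H_t,c\Delta)$ is klt for some $c>0$ independent of $t$ and $\Delta$.

Suppose that $H_t$ is projective and $L_t$ is negative on an extremal ray $R$.
Adding a small ample class to $L_t$, we find such a $\Delta$ with $\Delta\cdot R\leq\frac12L_t\cdot R$.
The cone theorem~\cite[Theorem 3.7]{KM98} gives a curve $C$ with
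\begin{equation}\label{eq:length}
0<-L_t\cdot C\leq N:=4\dim H/c.
\end{equation}

Choose a real hyperplane in $\ell^\perp_\rr$ which contains $\re\sigma$ and $\operatorname{Im}\sigma$, but not $\ell$.
Approximate it by infinitely many distinct rational hyperplanes $\ker\lambda$, with $\lambda\in(\ell^\perp)^*$ primitive.
Then $|\lambda(\ell)|\to\infty$.
So we may fix $\lambda$ with $|\lambda(\ell)|>N$ such that $(\ker\lambda)_\cc$ contains periods of our family.
Let $t$ be a very general such period.
Then $NS(H_t)_\qq=(\ker\lambda)^\perp_\qq$ has signature $(1,1)$, so $H_t$ is projective.
A curve on $H_t$ defines an integral functional on $\ell^\perp$ which vanishes on $\ker\lambda$, hence an integral multiple of $\lambda$.
Thus~\eqref{eq:length} is impossible, and $L_t$ is nef.

By Theorem~\ref{thm:syz}.(1), $L_t$ is semiample. Being isotropic, it defines a Lagrangian fibration.
By Theorem~\ref{thm:syz}.(2), there is $k$ with $h^0(H_s,L_s^k)\geq2$ for all $s$ near $t$.
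This is a closed analytic condition on $s$, so $h^0(H,L^k)\geq2$. This contradicts $a(H)=0$.
\end{proof}

\begin{lemma}\label{lem:sympl}
Let $Z$ be an irreducible symplectic variety containing no divisor, and let $Z^0\subset Z_{\rm reg}$ be Zariski open in $Z$.
\begin{enumerate}
\item Every finite-dimensional complex representation of $\pi_1(Z^0)$ has finite image.
\item Let $\Theta$ be a closed positive $(1,1)$-current on $Z^0$. If its class in $H^2(Z^0,\rr)$ is a real combination of classes of line bundles which extend to coherent sheaves on $Z$, then $\Theta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $Z\setminus Z^0$ has codimension at least two, so $\pi_1(Z^0)=\pi_1(Z_{\rm reg})$.
The variety $Z$ has a projective locally trivial deformation $Z_t$~\cite{BL22}, and the two smooth loci are homeomorphic~\cite{AV21}.
For every quasi-\'etale cover $Z'$ of either variety, we have $2h^1(\oo_{Z'})=b_1(Z'_{\rm reg})$.
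So $Z_t$ has augmented irregularity zero.
For projective klt varieties with trivial canonical class and augmented irregularity zero, the assertion is~\cite[Theorem I]{GGK19}.

(2) Apply Lemma~\ref{lem:contract} to a resolution of $Z$, with $E=0$.
We obtain a strongly $\qq$-factorial model $H$ with $K_H\sim_\qq0$.
The top power of $\sigma$ has no zeros on $H_{\rm reg}$, so $H$ is primitive symplectic.
Let $\mu\colon Y\to H$ be a K\"ahler resolution which also dominates $Z$.

By the Remmert--Stein theorem, $Z^0$ contains no divisor. So $\Theta$ has no divisorial part and puts no mass on proper analytic sets.
We may therefore shrink $Z^0$ and regard it as an open subset of $Y$.
Let $p$ be a finite map from a small open subset of $Z$ onto a polydisc.
The current $p_*\Theta$ is defined outside codimension two, so it extends as $dd^c\psi$ with $\psi$ psh.
Since $\Theta\leq dd^c(\psi\circ p)$, the current $\Theta$ has finite mass on $Y$.
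Its trivial extension to $Y$ is closed by the Skoda--El Mir theorem, and has no divisorial part.
Hence its class $\alpha$ is a limit of push-forwards of K\"ahler classes under modifications~\cite[\S\S2--3]{Bou04}.

The kernel of $H^2(Y,\rr)\to H^2(Z^0,\rr)$ is spanned by divisors, so $\alpha\in NS(Y)_\rr$.
Write $\alpha=\mu^*\beta-E$, with $\beta\in NS(H)_\rr$ and $E$ exceptional.
Psh functions extend across sets of codimension two in normal varieties.
Thus $\Theta$ induces a positive current with local potentials on $H$ in the class $\beta$, and $\mu^*\beta$ is pseudo-effective.
As $(\sigma\bar\sigma)^{m-1}$ is a closed positive form whose class comes from $H$, we get
\[
\int_Y(\mu^*\beta)^2(\sigma\bar\sigma)^{m-1}=\int_Y\alpha\cdot\mu^*\beta\cdot(\sigma\bar\sigma)^{m-1}\geq0.
\]
By Lemma~\ref{lem:negdef}, we have $\beta=0$, and so $\Theta=0$.
\end{proof}

\section{Pseudo-effective pairs}

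This section contains the proofs of Theorem~\ref{thm:rank} and Theorem~\ref{thm:main}.(1).
We begin with the fibers. The first half of the next proof is Fujiki's almost homogeneity argument~\cite{Fuj83}, with a boundary added.

\begin{lemma}\label{lem:toric}
Let $(X,D)$ be as in Theorem~\ref{thm:rank}, and let $\pi\colon X\to Z$ be a projective fibration.
Assume that every meromorphic function on $X$ is constant on the general fiber.
Then $X_z\setminus D_z$ is an algebraic torus for general $z\in Z$.
\end{lemma}

\begin{proof}
Embed $X$ in $\pp(\mathcal E)$, where $\mathcal E$ is coherent of rank $r$ on $Z$.
For general $z$, a point $x\in X_z$ and a frame of $\mathcal E$ at $z$ determine a point
\[
(X_z,D_z,x)\in{\rm Hilb}(\pp^{r-1})\times{\rm Hilb}(\pp^{r-1})\times\pp^{r-1}.
\]
Let $M$ be the Zariski closure of the set of these points.
By Rosenlicht's theorem, invariant rational functions separate the $GL_r$-orbits in a Zariski open subset of $M$.
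They induce meromorphic functions on $X$, because $\mathcal E$ has a meromorphic frame near every point of $Z$.
Hence the general points of $X_z$ give a single orbit.
That is, a connected linear algebraic group $G\subset{\rm Aut}(X_z,D_z)$ has a dense orbit on $X_z$.

Let $k=\dim X_z$. The wedge product of $k$ suitable vector fields from ${\rm Lie}(G)$ is a non-zero section of $-(K_{X_z}+D_z)$.
For almost every $z$, the class $K_{X_z}+D_z$ is pseudo-effective, and so it is numerically trivial. The same then holds for general $z$.
Thus the section has no zeros, and ${\rm Lie}(G)$ trivializes $T_{X_z}(-\log D_z)$.
Logarithmic forms are closed, so $G$ is commutative and $X_z\setminus D_z\simeq G$.
The invariant $1$-forms of $G$ are logarithmic, so no non-zero one is the differential of a regular function.
Hence $G$ has no additive factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
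We may modify $X$, adding the exceptional locus to $D$.
So we assume that the algebraic reduction $X\to A$ is holomorphic and that the MRC fibration $X\to R$ is a projective morphism.
It suffices to show that every $h\in\oo(X\setminus D)$ is constant on the very general fiber of $X\to A$.

Resolving the Stein factorization of $X\to R\times A$, we obtain fibrations
\[
X\xrightarrow{\ \pi\ }Z\xrightarrow{\ f\ }A,
\]
with $Z$ a compact K\"ahler manifold and $\pi$ projective.
The map $f$ is an algebraic reduction.
Its very general fiber $F$ is not uniruled, since otherwise $R$ would be covered by rational curves.

By Lemma~\ref{lem:toric}, there is a Zariski open set $Z^0\subset Z$ over which $(X,D)$ is log smooth and the fibers of $X\setminus D$ are algebraic tori.
We pass to a generically finite cover of $Z$, \'etale over $Z^0$, and to the Stein factorization over $A$, so that the components of $D_z$ have trivial monodromy.
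This preserves the algebraic dimensions and the non-uniruledness of $F$.
We may also assume that $E=Z\setminus Z^0$ is a divisor.

The character lattices of the tori are now identified with one lattice $\Lambda$.
For $\lambda\in\Lambda$, let $D_\lambda$ be the combination of horizontal components of $D$ which restricts to the divisor of the character $\lambda$.
Set $L_\lambda=(\pi_*\oo_X(-D_\lambda))^{**}$, a line bundle on $Z$.
Its local sections over $Z^0$ are the functions which restrict to a multiple of $\lambda$ on each fiber.
These sections locally identify $X\setminus D\to Z^0$ with a product.
So $h$ has a Laurent expansion
\[
h=\sum_{\lambda\in\Lambda}h_\lambda,\qquad h_\lambda\in H^0(Z^0,L_\lambda).
\]

By Lemma~\ref{lem:ueno}, we have $\kappa(K_F+E|_F)\leq0$.
So $E|_F$ is contracted by a map $F\dashrightarrow F'$ as in Lemma~\ref{lem:contract}.
Then $h_\lambda|_F$ is a section of a reflexive sheaf on $F'$ defined outside codimension two, and it extends.
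Thus $h_0|_F$ is constant, and each $h_\lambda|_F$ is a section of $L_\lambda(jE)|_F$ for some $j$.

Suppose that $h_\lambda\neq0$ for some $\lambda\neq0$.
Since $F$ is very general, Lemma~\ref{lem:ueno} gives a non-zero meromorphic section of $L_\lambda$.
This is a meromorphic function on $X$ which is not constant on the fibers of $\pi$, a contradiction.
Hence $h=h_0$.
\end{proof}

If $X\setminus D$ is Stein, we obtain $a(X)=\dim X$. A K\"ahler Moishezon manifold is projective, so Theorem~\ref{thm:main}.(1) follows.

\section{Plurisubharmonic functions on principal bundles}

The goal of this section is Theorem~\ref{thm:liouville}.
The first three subsections are purely analytic.

\subsection{Concave manifolds}
We use a variant of Andreotti's pseudoconcavity~\cite{And63}.
A \emph{bordered curve} in a manifold $W$ is a holomorphic map $\gamma$ to $W$, defined near a compact connected Riemann surface $C$ with non-empty smooth boundary.
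An open set $\Omega\subset W$ is \emph{full} if $\gamma(\partial C)\subset\Omega$ implies $\gamma(C)\subset\Omega$.
Strict sublevel sets of psh functions are full.

For $O\subset W$ open, the union of the bordered curves with boundary in $O$ is open.
Indeed, the graph of $\gamma$ has a Stein neighborhood~\cite{Siu76}, so $\gamma$ can be deformed to move any given point in any direction.
Iterating this operation gives the smallest full open set containing $O$, denoted by $\hull(O)$.
Hulls commute with automorphisms and with increasing unions.

\begin{definition}
A manifold $W$ is \emph{concave} if $W=\hull(O)$ for some open $O\Subset W$.
\end{definition}

A psh function on a concave manifold attains its maximum, so it is constant.
Principal bundles with connected structure group are trivial over open Riemann surfaces.
Hence bordered curves lift to such bundles, through any prescribed point.

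\begin{lemma}\label{lem:concave}
Let $Z$ be a normal compact variety and $\Sigma\supset Z_{\rm sing}$ an analytic set of codimension at least two.
Then $Z\setminus\Sigma$ is concave.
\end{lemma}

\begin{proof}
Let $d=\dim Z$ and embed a neighborhood of $z_0\in\Sigma$ in $\cc^N$.
Near $z_0$, a general affine subspace $\Lambda_0\ni z_0$ of codimension $d-1$ cuts $Z$ in a curve and meets $\Sigma$ only at $z_0$.
Take a thin closed spherical shell $\mathcal S$ of small radius around $z_0$, and an open set $O\Subset Z\setminus\Sigma$ containing $\Lambda_0\cap Z\cap\mathcal S$.
Let $z\notin\Sigma$ be close to $z_0$.
A general subspace $\Lambda\ni z$ close to $\Lambda_0$ misses $\Sigma$, and $\Lambda\cap Z\cap\mathcal S\subset O$.
Normalizing $\Lambda\cap Z$ and cutting it along a general sphere in $\mathcal S$, we see that $z\in\hull(O)$.
We conclude by compactness.
\end{proof}

\subsection{Solvable groups}
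The key point is that a failure of concavity produces an equivariant psh function.

\begin{lemma}\label{lem:line}
Let $W$ be concave and let $P\to W$ be a principal bundle with group $\cc$ or $\cc^*$.
Write $p+b$ for the action of $b\in\cc$, through the exponential in the second case.
If $P$ is not concave, then there are $\zeta\in\cc$ with $|\zeta|=1$ and a psh function $u$ on $P$ such that
\begin{equation}\label{eq:equiv}
u(p+b)=u(p)+\re(\bar\zeta b).
\end{equation}
For fixed $\zeta$, these functions form a compact convex subset of $L^1_{\rm loc}(P)/\rr$.
\end{lemma}

\begin{proof}
Choose an open set $O\Subset P$ whose image has hull $W$.
Since bordered curves lift, $\hull(O+\cc)=P$.
Writing $\mathbb D_R$ for the open disc of radius $R$, we get:
\begin{equation}\label{eq:exhaust}
\text{each compact subset of $P$ lies in $\hull(O+\mathbb D_R)$ for some $R$.}
\end{equation}
Let $H_\zeta=\{b:\re(\bar\zeta b)<-2\}$.
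Suppose that $\hull(O+H_\zeta)=P$ for all $\zeta$.
Then $\overline O\subset\hull(O+C_\zeta)$ for some compact $C_\zeta\subset H_\zeta$.
The same set $C_\zeta$ works for all nearby directions, so we may assume that all $C_\zeta$ lie in one disc $\mathbb D_M$.
For $r\geq R_0:=M^2+1$ and $c\in C_\zeta$, we have
\[
|c+r\zeta|^2<r^2-4r+M^2<(r-1)^2.
\]
Hence $O+r\zeta\subset\hull(O+\mathbb D_{r-1})$.
It follows that $O+\mathbb D_{R+1}\subset\hull(O+\mathbb D_R)$ for all $R\geq R_0$.
By induction $P=\hull(O+\mathbb D_{R_0})$, so $P$ is concave, a contradiction.

Thus $\Omega=\hull(O+H_\zeta)\neq P$ for some $\zeta$.
We have $\Omega+b\subset\Omega$ whenever $\re(\bar\zeta b)\leq0$, and $\Omega$ meets every fiber by~\eqref{eq:exhaust}.
Set
\[
u(p)=\inf\{t\in\rr: p-t\zeta\in\Omega\}\in[-\infty,\infty).
\]
This function satisfies~\eqref{eq:equiv} and $\{u<t\}=\Omega+t\zeta$.
So it is upper semicontinuous and not identically $-\infty$.
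Let $\gamma$ be a closed analytic disc in $P$, and let $g$ be a polynomial with $u\circ\gamma<\re g$ on the boundary.
The disc $\gamma-\zeta g$ has boundary in $\Omega$, so it lies in $\Omega$.
Hence $u\circ\gamma<\re g$ everywhere, and $u$ is psh.

Finally, by~\eqref{eq:exhaust}, the psh solutions of~\eqref{eq:equiv} with $\sup_Ou=0$ are locally uniformly bounded above.
The last assertion follows from the standard compactness theorem for psh functions.
\end{proof}

\begin{proposition}\label{prop:solvable}
Let $W$ be concave, $B$ a connected solvable linear algebraic group, and $P\to W$ a principal $B$-bundle.
Then at least one of the following holds.
\begin{enumerate}
\item The manifold $P$ is concave.
\item There is a non-constant holomorphic map $h\colon P\to\cc$ which is equivariant for an algebraic action of $B$ on $\cc$ by affine maps.
\item There are a non-zero continuous homomorphism $\chi\colon B\to\rr$ and a psh function $u$ on $P$ with $u(pb)=u(p)+\chi(b)$.
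\end{enumerate}
\end{proposition}

\begin{proof}
Choose connected normal algebraic subgroups $B=B_0\supset\dots\supset B_k=1$ with one-dimensional quotients.
If (1) fails, there is $i$ such that $P/B_i$ is concave and $P/B_{i+1}$ is not.
We may divide by $B_{i+1}$. Then $A=B_i$ is one-dimensional, and Lemma~\ref{lem:line} applies to $P\to P/A$.
Let $\mathcal K$ be the resulting non-empty compact convex set.

If $A$ is central, then $B$ acts on $\mathcal K$ by continuous affine maps.
The Markov--Kakutani theorem, applied along the derived series, gives a fixed point.
Thus $u(pb)=u(p)+\chi(b)$ for a continuous homomorphism $\chi$ which is non-zero on $A$. This is (3).

Otherwise, $A=\cc$ and $b^{-1}ab=w(b)a$ for a surjective character $w$ of $B$.
Take $u\in\mathcal K$ and $b_0$ with $w(b_0)=-1$.
The psh function $u+b_0^*u$ descends to $P/A$, so it is constant. Hence $u$ is pluriharmonic.
As $B$ is connected, we have $[d^cu]=b_0^*[d^cu]=-[d^cu]$ in $H^1(P,\rr)$.
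So $u=\re(\bar\zeta h)$ for a holomorphic function $h$, and $h(p+a)=h(p)+a$.
For $b\in B$, the function $h(pb)-w(b)h(p)$ descends to $P/A$, so it is constant.
Thus $h$ is equivariant for a holomorphic affine action with linear part $w$.
This action is algebraic on a maximal torus, and also on the unipotent radical, which acts by translations. This is (2).
\end{proof}

\subsection{Semisimple groups}
The next lemma is a version of Berndtsson's Pr\'ekopa theorem~\cite{Ber98} and of the flatness criterion of Cao and P\u aun~\cite{CP17}.
We follow the method of~\cite{HPS18}.

Let $S$ be a connected semisimple group with maximal compact subgroup $\mathsf K$.
Let $Q\to M$ be a principal $S$-bundle over a manifold, and $\Phi$ a $\mathsf K$-invariant psh function on $Q$.
Let $V$ be an $S$-module with a $\mathsf K$-invariant hermitian norm, and set $E=Q\times^SV$.
The line bundle $\det E$ is trivialized by a fixed element of $\det V$.
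Using Haar measure, define
\[
\|e\|^2=\int_{Q_z}|p^{-1}e|^2e^{-\Phi(p)}\,dp\qquad(e\in E_z).
\]
Let $\varphi(z)=-\log\det\|\cdot\|^2$ if this norm is finite on $E_z$, and $\varphi(z)=-\infty$ otherwise.

\begin{lemma}\label{lem:prekopa}
If $\varphi\not\equiv-\infty$, then $\varphi$ is psh. If moreover $\varphi$ is constant, then $E$ is unitary flat.
\end{lemma}

\begin{proof}
Approximating $e^{-\Phi}$ from below by continuous functions with compact support shows that $\varphi$ is upper semicontinuous.
Let $\varphi(z)>-\infty$, and let $\Delta\Subset M$ be a small coordinate polydisc centered at $z$.
We identify $Q|_\Delta$ with the Stein manifold $\Delta\times S$, and write ${\rm av}$ for the average over $\Delta$.
Haar measure is the squared modulus of a holomorphic volume form.
So the optimal Ohsawa--Takegoshi theorem~\cite{Blo13,GZ15} extends the function $g\mapsto g^{-1}e$ on $\{z\}\times S$ to a holomorphic map $\xi\colon\Delta\times S\to V$ with
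\[
{\rm av}\int_S|\xi|^2e^{-\Phi}\leq\|e\|^2.
\]
Replacing $\xi(w,g)$ by $\int_{\mathsf K}k\,\xi(w,gk)\,dk$ preserves these properties.
The new map is $\mathsf K$-equivariant, hence $S$-equivariant.
So it is a section $s$ of $E$ with $s(z)=e$ and ${\rm av}\|s\|^2\leq\|e\|^2$.

Extend an orthonormal basis of $E_z$ in this way to sections $s_1,\dots,s_r$.
The holomorphic function $\delta=s_1\wedge\dots\wedge s_r$ satisfies $\log|\delta(z)|^2=\varphi(z)$.
By the inequalities of Hadamard and Jensen,
\[
\varphi(z)-{\rm av}\,\varphi\leq{\rm av}(\log|\delta|^2-\varphi)\leq\sum_i{\rm av}\log\|s_i\|^2\leq0.
\]
This holds in every coordinate system, so $\varphi$ is psh.
If $\varphi$ is constant, then equality holds. So the $s_i$ are orthonormal almost everywhere, and $|\delta|$ is constant.
The transition matrices between such frames are holomorphic and unitary, hence locally constant.
\end{proof}

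\subsection{The Liouville theorem}
Let $Z$ and $\mathcal E$ be as in Theorem~\ref{thm:liouville}.
Every finite cover of $Z$ is quasi-\'etale, so it is again irreducible symplectic without divisors.
Consider all holomorphic reductions $P\to Z^0$ of the frame bundle ${\rm Fr}$ of $\mathcal E$ to an algebraic subgroup $G\subset GL_r$, where $Z^0$ is a smooth Zariski open subset of a finite cover of $Z$.
We call $P$ \emph{minimal} if $G$ is connected and $\dim G$ is as small as possible.
Minimal reductions exist, because the \'etale cover $P/G^\circ\to Z^0$ extends to a finite cover by the Grauert--Remmert theorem.
They stay minimal after shrinking $Z^0$ and after finite covers.
We fix one and rename the cover $Z$.

By Levi's theorem, meromorphic functions extend locally across $Z\setminus Z^0$.
Bundles associated with $GL_r$-modules extend to coherent sheaves on $Z$. By Levi's theorem again, so do their subbundles, and meromorphic sections of their projectivizations extend meromorphically.
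Every $G$-module is a subquotient of a $GL_r$-module, so all vector bundles associated with $P$ extend to coherent sheaves on $Z$.

\begin{lemma}\label{lem:minimal}
Let $V$ be an algebraic $G$-module. Every equivariant meromorphic map $P\dashrightarrow\pp(V)$ is constant.
\end{lemma}

\begin{proof}
Let $M$ be the Zariski closure of the image.
Invariant rational functions on $M$ induce meromorphic functions on $Z$, so they are constant.
By Rosenlicht's theorem, $M$ has a dense orbit $G/G_1$.
Embed $GL_r/G_1$ in the projectivization of a $GL_r$-module.
Our map gives a meromorphic section of the associated projective bundle, lying generically in ${\rm Fr}/G_1$.
This section extends meromorphically to $Z$, so it is a holomorphic section of ${\rm Fr}/G_1$ over a Zariski open set.
By minimality $G_1=G$, and $M$ is a point.
\end{proof}

The lemma also applies to equivariant maps to affine spaces and to Grassmannians.
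In particular, a coherent subsheaf of $P\times^GV$ agrees generically with $P\times^GV'$ for a submodule $V'\subset V$.

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
We show that every minimal reduction $P$ is concave.
Let $B\subset G$ be a Borel subgroup and $W=P/B$.
The map $W\to Z^0$ is proper, and bordered curves lift through every point.
So $W$ is concave by Lemma~\ref{lem:concave}.
We must exclude cases (2) and (3) of Proposition~\ref{prop:solvable}.

In case (2), the restriction of $h$ to a fiber $pG$ is a holomorphic section of a homogeneous algebraic affine line bundle on $G/B$.
These sections form a finite-dimensional affine space with an algebraic $G$-action.
We get a non-constant equivariant map from $P$ to this space, contrary to Lemma~\ref{lem:minimal}.
We exclude case (3) in three steps.

\medskip\noindent
\emph{Step 1. If $\Psi$ is psh on $P$ and $\Psi(pg)=\Psi(p)+\chi_0(g)$ for a continuous homomorphism $\chi_0\colon G\to\rr$, then $\chi_0=0$.}

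Write $\chi_0=\sum c_i\log|\lambda_i|+\re\alpha$, where the $\lambda_i$ form a basis of the characters of $G$ and $\alpha\colon G\to\cc$ is an algebraic homomorphism.
The current $dd^c\Psi$ descends to a closed positive current on $Z^0$.
Up to a non-zero factor, its de Rham class is $\sum c_i\,c_1(L_{\lambda_i})$, where $L_\lambda$ is the line bundle associated with $\lambda$.
The additive part contributes nothing, since $H^1(\oo)$ maps to zero in $H^2(\rr)$ in the long exact sequence of $0\to i\rr\to\oo\to\re\oo\to0$.
By Lemma~\ref{lem:sympl}.(2), the current vanishes.

If some $c_i\neq0$, then the classes $c_1(L_{\lambda_i})$ satisfy a rational relation.
So $c_1(L_\lambda)=0$ in $H^2(Z^0,\qq)$ for a non-trivial character $\lambda$.
Extend $L_\lambda$ to a resolution of $Z$.
This resolution has $h^1(\oo)=0$, so the extension is $\qq$-linearly equivalent to a divisor supported outside $Z^0$.
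Hence a power of $L_\lambda$ is trivial. This gives a non-constant equivariant map $P\to\cc^*$, contrary to Lemma~\ref{lem:minimal}.

Thus $\chi_0=\re\alpha$. If $\alpha\neq0$, then $\Psi$ is a pluriharmonic function on the $\cc$-bundle $P/\ker\alpha$, which has $b_1=0$ by Lemma~\ref{lem:sympl}.(1).
So $\Psi=\re h$ with $h$ holomorphic and $h(pg)=h(p)+\alpha(g)$. This again contradicts Lemma~\ref{lem:minimal}.

\medskip\noindent
\emph{Step 2. From $u$ and $\chi$ as in case (3), we construct a psh function which grows along the semisimple directions.}

Let $R$ be the solvable radical of $G$.
The differential of $\chi|_R$ is the real part of a $B$-invariant vector of ${\rm Lie}(R)^*$. This vector is $G$-invariant, because $G/B$ is complete.
So $\chi|_R$ extends to a homomorphism $\chi_0\colon G\to\rr$ which is trivial on a semisimple Levi subgroup.
Write that subgroup as $S\cdot S'$, where $S'$ is the product of the simple factors on whose intersection with $B$ the homomorphism $\chi$ vanishes.
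The function $u$ is $S'$-invariant, since the flag variety of $S'$ is compact.
Let $\mathsf K\subset S$ be a maximal compact subgroup, and set
\[
G'=R\cdot S',\qquad\Phi(p)=\int_{\mathsf K}u(pk)\,dk.
\]
Then $\Phi$ is psh and $\mathsf K$-invariant. Since $G'$ is normal in $G$, we have
\begin{equation}\label{eq:Phi}
\Phi(pg)=\Phi(p)+\chi_0(g)\qquad(g\in G').
\end{equation}
Let $\|s\|$ be the operator norm in a faithful $S$-module. We claim that, for some $p\in P$ and some $\epsilon,C>0$,
\begin{equation}\label{eq:growth}
\Phi(ps)\geq\epsilon\log\|s\|-C\qquad(s\in S).
\end{equation}

The set where $e^{-ju}$ is not locally integrable is analytic and $B$-invariant.
So it comes from a proper analytic subset $\Sigma_j\subset W$.
For $k$ large, the sections of $-kK_{W/Z^0}$ vanishing on $\Sigma_j$ form a non-zero coherent subsheaf of $P\times^GH^0(G/B,-kK_{G/B})$.
By Lemma~\ref{lem:minimal}, its general fiber is a $G$-submodule, which has no base points.
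Hence $\Sigma_j$ does not dominate $Z^0$.
By Fubini's theorem and the $G'$-equivariance of $u$, we can choose $p$ so that $e^{-ju}$ is locally integrable on $pS$ for every integer $j\geq1$.

Let $v_i\in V_i$ be highest weight vectors for suitable multiples of the fundamental weights of $S$.
There are real numbers $c_i$ such that
\[
u(ps)=\sum c_i\log|sv_i|+\phi(s),
\]
where $\phi$ is a function on the flag variety of $S$.
The class with coordinates $c_i$ on this flag variety is pseudo-effective, hence nef. So all $c_i\geq0$.
By the definition of $S$, each simple factor has some $c_i>0$.
The function $a\mapsto\int_{\mathsf K}\log|akv_i|\,dk$ is bounded below on the unit sphere of ${\rm End}(V_i)$, since $V_i$ is irreducible. Therefore
\[
\int_{\mathsf K}\sum c_i\log|skv_i|\,dk\geq\sum c_i\log\|s\|_{V_i}-C\geq2\epsilon\log\|s\|-C'.
\]
Let $\nu$ be the $\mathsf K$-invariant probability measure on the flag variety.
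We have $s_*\nu\leq C\|s\|^N\nu$ for some $N$. By Jensen's inequality,
\[
\int_{\mathsf K}\phi(sk)\,dk\geq-\frac1j\log\int e^{-j\phi}\,d(s_*\nu)\geq-\frac Nj\log\|s\|-C_j.
\]
Taking $j>N/\epsilon$ proves~\eqref{eq:growth}.

\medskip\noindent
\emph{Step 3. We reach a contradiction.}

The Haar volume of $\{\|s\|\leq r\}$ grows at most polynomially in $r$.
By~\eqref{eq:growth}, the finiteness hypothesis of Lemma~\ref{lem:prekopa} holds for any given module if we use the weight $t\Phi$ with $t$ large.

First, apply that lemma to $P\to P/S$ and the trivial module.
We get a psh function $\Psi(p)=-\log\int_Se^{-t\Phi(ps)}ds$.
By~\eqref{eq:Phi}, it satisfies $\Psi(pg)=\Psi(p)+t\chi_0(g)$ for all $g\in G$.
Step 1 gives $\chi_0=0$. As $\chi\neq0$, the group $S$ is non-trivial.

Now $\Phi$ descends to $Q=P/G'$, a principal bundle over $Z^0$ with non-trivial semisimple group $G/G'$.
Apply Lemma~\ref{lem:prekopa} to $Q$ and the adjoint module $V$.
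The function $\varphi$ is constant, because $Z^0$ is concave.
So $P\times^GV$ is unitary flat. By Lemma~\ref{lem:sympl}.(1), it becomes trivial on a finite cover.
On that cover, Lemma~\ref{lem:minimal} shows that a non-zero section comes from a $G$-invariant vector of $V$.
There is no such vector, and the proof is complete.
\end{proof}

\section{The base of the MRC fibration}

Theorem~\ref{thm:main}.(2) is a special case of the following statement.

\begin{theorem}
Let $X$ be a compact K\"ahler manifold with a Zariski open subset $U$ whose points are separated by holomorphic functions.
Let $Z$ be the base of the MRC fibration of $X$, and $F$ a very general fiber of the algebraic reduction of $Z$.
Then $F$ is bimeromorphic to the quotient of a complex torus by a finite group.
\end{theorem}

\begin{proof}
After modifications, and after shrinking $U$, we may assume that $Z$ is a compact K\"ahler manifold with holomorphic algebraic reduction and that $\pi\colon X\to Z$ is projective.
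The manifold $F$ is not uniruled, and $\kappa(F)\leq0$ by Lemma~\ref{lem:ueno}.

Among the contractions $F\dashrightarrow F'$ given by Lemma~\ref{lem:contract}, choose one which contracts as many divisors as possible.
This number is at most $b_2(F)$, because exceptional divisors are linearly independent in the cohomology of a common resolution.
Then
\begin{equation}\label{eq:moves}
\kappa(F',\Delta)>0\quad\text{for every non-zero reduced divisor $\Delta$ on $F'$.}
\end{equation}
Otherwise, Lemma~\ref{lem:contract} would apply to the sum of the contracted divisors and the strict transform of $\Delta$.

Let $T\times Y\to F'$ be the cover given by Theorem~\ref{thm:bb}.
Every quasi-\'etale cover of $T\times Y$ is dominated by a product of quasi-\'etale covers of the factors.
So on the Galois closure, the foliation with leaves $T\times\{y\}$ is the one spanned by the global vector fields.
Hence this foliation descends to $F'$.

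We claim that $a(Y)=0$.
Otherwise, take a non-constant meromorphic function on $Y$.
The coefficients of its minimal polynomial over the function field of $F'$ are constant along the foliation, and one of them is non-constant.
Let $\Delta$ be its polar divisor on $F$.
Then $\dim|\Delta|>0$, and the transform of $\Delta$ on $T\times Y$ misses the general $T\times\{y\}$.
Let $\Delta'$ lie in the same connected component of the space of effective divisors on $F$.
The line bundle $\theta=\oo_F(\Delta'-\Delta)$ belongs to ${\rm Pic}^0(F)$.
Its pull-back to a general $T\times\{y\}$ has a non-zero section, so it is trivial.
The map ${\rm Pic}^0(F)\to{\rm Pic}^0(T)$ has finite kernel, because $h^1(\oo_Y)=0$.
By connectedness, $\theta$ is trivial.
So the component equals $|\Delta|$, contrary to Lemma~\ref{lem:linear}. This proves the claim.

Next, $Y$ contains no divisor $E$.
Indeed, the image of $T\times E$ in $F'$ would be tangent to the foliation, so its preimage would have the form $T\times E'$.
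This has Iitaka dimension zero since $a(Y)=0$, contrary to~\eqref{eq:moves}.
Thus each factor of $Y$ is an irreducible symplectic variety without divisors.

Suppose that there is such a factor $H$.
Its copy through a general point of $T\times Y$ gives a non-constant meromorphic map $H\dashrightarrow Z$ whose image contains a general point of $F$.
Embed $X$ in the projectivization of a coherent sheaf on $Z$, and pull back.
We obtain a coherent sheaf $\mathcal E$ on $H$ and, over a Zariski open set $H^0$, families
\[
D_H\subsetneq X_H\subset\pp(\mathcal E|_{H^0})
\]
induced by $X\setminus U$ and $X$.
After shrinking $H^0$, both are cut out by subbundles of a symmetric power of $\mathcal E$.
Pass to a finite cover, shrink again, and take a minimal reduction $P$ with group $G$.
By Lemma~\ref{lem:minimal}, these subbundles come from $G$-submodules.
Hence $X_H\setminus D_H=P\times^GM$ for a non-empty quasi-projective $G$-scheme $M$.
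For $x\in M$, the rule $p\mapsto[p,x]$ defines a holomorphic map $P\to U$.
It is non-constant, as it lifts $H^0\to Z$.
So $P$ carries a non-constant holomorphic function.
This is impossible, since the proof of Theorem~\ref{thm:liouville} shows that $P$ is concave.

Therefore $Y$ is a point.
The Galois closure of $T\to F'$ is \'etale over $T$ by purity, so it is a torus.
\end{proof}

\section{Examples}

We close with three examples on the sharpness of our results.

\begin{example}\label{ex:tori}
Let $T$ be a complex torus of dimension $g>0$, and set
\[
T^\natural=H_1(T,\cc)/H_1(T,\zz)\simeq(\cc^*)^{2g}.
\]
The Hodge filtration makes $T^\natural$ a principal $\cc^g$-bundle over $T$. This is Serre's construction.
Its projective completion $X_T$ is a K\"ahler $\pp^g$-bundle over $T$, and the divisor $D$ at infinity satisfies $K_{X_T}+D\sim-gD$.
If $T$ is not projective, then neither is $X_T$.

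Let $\Gamma\subset{\rm Aut}(T)$ be finite.
The group $T^\natural$ is the complexification of the real torus $T$, so $\Gamma$ acts on it.
The action is affine on the fibers over $T$, and so it extends to $X_T$.
Take a faithful $\Gamma$-module $V$ and an invariant affine open set $V^0\subset V$ on which $\Gamma$ acts freely.
Then $(T^\natural\times V^0)/\Gamma$ is a Stein manifold.
A log resolution of $(X_T\times\pp(V\oplus\cc))/\Gamma$ is a K\"ahler compactification of it, with rational general fiber over $T/\Gamma$.
Thus every non-uniruled finite quotient of a torus is the MRC base of a K\"ahler compactification of a Stein manifold.
\end{example}

\begin{example}\label{ex:three}
Let $0\to E_1\to T\to E_2\to0$ be a non-projective extension of elliptic curves.
Choose a class in $H^1(T,\oo_T)$ which is non-zero on $E_1$, and let $G$ be the corresponding extension of $T$ by $\cc$.
The kernel of $G\to E_2$ is $E_1^\natural\simeq(\cc^*)^2$.
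The preimage of $E_2\setminus\{0\}$ is a principal $(\cc^*)^2$-bundle over an open Riemann surface, so it is Stein.
It is Zariski open in a $\pp^1$-bundle over $T$, which is a non-projective K\"ahler threefold.
\end{example}

\begin{example}
The K\"ahler hypothesis is needed in Theorem~\ref{thm:rank}.
A parabolic Inoue surface $X$ contains an elliptic curve $E$ and a cycle $C$ of rational curves, with $K_X+E+C\sim0$. We may take $C$ with at least three components.
The complement of $C$ is the total space of a negative line bundle on $E$~\cite{Eno81}.
So $X\setminus(E\cup C)$ has a holomorphic map of rank two to some $\cc^N$, whereas $a(X)=0$.
\end{example}

\end{document}
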